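\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\title{Holographic reconstruction of stationary spacetimes:\\ a boundary control approach.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Klein--Gordon field on a smooth stationary asymptotically anti-de Sitter spacetime. We prove that its boundary two-point function, known on an arbitrarily small open part of the conformal boundary, determines the spacetime up to the natural gauge. We assume no analyticity, no field equations, no spatial symmetry and nothing about light rays. Exteriors of black holes are allowed.
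\end{abstract}

\section{Introduction.}

We first recall the inverse problem for a stationary metric in a bounded region. Then we describe what becomes of it when the boundary is at infinity.

Let $X\subset\R^n$ be a smooth bounded simply connected domain from which finitely many obstacles have been removed. Let $g$ be a Lorentzian metric on $\R\times X$ that is smooth up to the boundary and independent of the time $t$. Assume that $\p_t$ is timelike and that the slices $t=\mathrm{const}$ are spacelike. Impose the Dirichlet condition on the obstacles, and measure the Dirichlet-to-Neumann (DN) operator of $\Box_g$ on the outer boundary. The measurements do not notice a diffeomorphism
\begin{equation}\label{map}
\psi(t,p)=(t+a(p),\varphi(p))
\end{equation}
that fixes the outer boundary. Eskin proved that there is no other ambiguity.

\begin{theorem}[{[E2], Theorem 2.3}]
If two such metrics have the same DN operator on the outer boundary for all times, then they are related by a map \eqref{map} that fixes the outer boundary.
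\end{theorem}

In particular the circulations of a moving medium around the obstacles can be measured. This is the optical Aharonov--Bohm effect.

An asymptotically anti-de Sitter (AdS) metric has a double pole at a timelike boundary, which therefore lies at infinite distance. In the holographic correspondence [W] one observes the rescaled limits of fields at this boundary. A basic inverse problem of the subject is the following: \emph{does the boundary two-point function of a scalar field determine the spacetime?}

Enciso, Uhlmann and Wrochna [EUW] showed that, outside a countable set of masses, the DN operator determines the Taylor series of the metric at the boundary. This recovers real analytic metrics and, in their setting, Einstein metrics. Engelhardt and Horowitz [EH] obtain the conformal class on a part of the spacetime from the singularities of higher correlation functions. S\'a Barreto [S] solved a Riemannian analogue, in which the spectral parameter, that is the mass, runs through all values. As far as we know, the problem for a smooth metric and a fixed mass has been open even for static spacetimes.

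The boundary control (BC) method of Belishev [B], including its versions in [E1], [E2], [E3], [KOP], requires coefficients that are regular at the observed boundary. So does the recent solution of the anisotropic Calder\'on problem [O]. After a conformal change the AdS equation has an inverse square potential exactly there. Unique continuation from the conformal boundary is known for sufficiently long times under convexity conditions [HS], [MS], and it can fail for time-dependent complex potentials [GS]. The BC method needs it for arbitrarily short times.

In this paper we solve the problem for smooth stationary spacetimes with a timelike Killing field and positive energy. In \S2 we state the results and reduce them to the main Theorem \ref{main}, which is proved in \S3.

The key idea comes from [E2]. One works in Goursat coordinates and uses two Green's formulas: the energy compares the two problems, and the skew form localizes the comparison. Two other steps of [E2] start at the boundary and are not available here, namely unique continuation and geometric optics. We replace the first by Lemma \ref{carl}, which combines the Gaussian regularization in time of [R], [T] with a fixed singular weight. We replace the second by a commutator argument. We also use the analyticity argument of Reeh and Schlieder [RS] and, in the global step, a space of germs as in [LU].

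\section{The inverse problem at the conformal boundary.}

Let $X$ be a connected smooth manifold of dimension $n\ge2$, with boundary $Y\neq\emptyset$ and interior $X^\circ$. Neither $X$ nor $Y$ has to be compact. Let $h$ be a Riemannian metric and $\theta$ a real one-form on $X$, both smooth up to $Y$, and put
\begin{equation}\label{G}
G=-(dt+\theta)^2+h,\qquad h\ \text{complete},\qquad \sup|\theta|_h<1 .
\end{equation}
The last condition makes the slices $t=\mathrm{const}$ spacelike. Let $\rho$ be the $h$-distance to $Y$.

A \emph{stationary asymptotically AdS metric} is a metric $g=\Omega^2G$ on $\R\times X^\circ$, where $\Omega\in C^\infty(X^\circ)$ is positive and $\rho\Omega$ is smooth up to $Y$ and equal to $1$ there. Thus $\Omega$ is the length of $\p_t$. The horizon of a black hole is at infinite $h$-distance and appears as a noncompact end of $X$. Examples are stationary stars and the exteriors of Schwarzschild--AdS black holes and black branes.

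Consider the Klein--Gordon equation with mass above the bound of [BF]:
\[
(-\Box_g+m^2)u=0,\qquad m^2=\nu^2-n^2/4,\quad \nu>0 .
\]
Put $w=\Omega^{(n-1)/2}$. Then $v=wu$ satisfies
\begin{equation}\label{P}
Pv\stackrel{def}{=}(-\Box_G+q)v=\alpha v_{tt}+Bv_t+(-\Delta_h+q)v=0,
\end{equation}
where $\alpha=1-|\theta|_h^2$, $B=2\theta^\sharp+\operatorname{div}\theta^\sharp$ is skew-symmetric, and
\begin{equation}\label{q}
q=m^2\Omega^2+w^{-1}\Delta_hw .
\end{equation}
We shall study \eqref{P} for any real $q\in C^\infty(X^\circ)$ with the following two properties. The first is that
\begin{equation}\label{sing}
\rho^2q\ \text{ is smooth up to }Y\text{ and equals }\nu^2-\tfrac14\text{ on }Y,
\end{equation}
where $\nu>0$ is locally constant on $Y$. The potential \eqref{q} has this property. The second is positivity of the energy: for each compact $K\subset X$ there is $c_K>0$ such that
\begin{equation}\label{pos}
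Q(f,f)\stackrel{def}{=}\int_X\big(|df|^2+q|f|^2\big)dV_h\ge c_K\|f\|^2_{H^1(K)},\qquad f\in C_0^\infty(X^\circ).
\end{equation}
For \eqref{q} with $m^2\ge0$ this is automatic. Indeed, $Q(wf,wf)=\int w^2(|df|^2+m^2\Omega^2|f|^2)dV_h$, and one applies Hardy's inequality near $Y$ and Poincar\'e's inequality elsewhere.

Let $\HH$ be the completion of the space of Cauchy data $C_0^\infty(X^\circ)^2$ in the norm
\[
\|v\|^2=Q(v,v)+\int_X\alpha|v_t|^2dV_h .
\]
Equation \eqref{P} defines a unitary group $e^{-itL}$ on $\HH$, with finite speed of propagation along the causal curves of $G$. This is the usual Dirichlet dynamics (c.f. [BF], [V]). For compact $X$ it is given by the Lax--Milgram lemma. It is the strong limit of the Dirichlet groups of smooth subdomains exhausting $X^\circ$, and inherits the finite speed from them. For noncompact $X$ one cuts $X$ off far from the support of the data, using \eqref{G}, and extends by density.

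We regard elements of $\HH$ as solutions, so that $L=i\p_t$. Solutions with data in $C_0^\infty(X^\circ)^2$ are called \emph{test states}. They belong to $\HH^\infty=\bigcap_kD(L^k)$.

By Lemma \ref{asym} below, every $v\in\HH^\infty$ has a smooth boundary value
\[
\gamma v=\lim_{\rho\to0}\rho^{-\frac12-\nu}v ,
\]
which is locally bounded by finitely many norms $\|L^kv\|$. In the AdS case $\gamma v=\lim\Omega^{n/2+\nu}u$. Let $f$ be a smooth compactly supported density on $\R\times Y$. Since $\gamma$ commutes with $\p_t$, integration by parts in $t$ shows that there is $Jf\in\HH^\infty$ with
\[
\langle v,Jf\rangle=\int_{\R\times Y}\gamma v\,\bar f,\qquad v\in\HH^\infty .
\]
Define the \emph{boundary commutator} and the \emph{boundary two-point function} at inverse temperature $\beta\in(0,\infty]$ by
\[
\mathcal C(f,f')=\langle LJf,Jf'\rangle,\qquad
\mathcal W_\beta(f,f')=\langle b_\beta(L)Jf,Jf'\rangle .
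\]
Here $b_\beta(\lambda)=\lambda/(1-e^{-\beta\lambda})$ and $b_\infty(\lambda)=\max(\lambda,0)$. Up to a constant factor these are the usual mode sums, and $\beta=\infty$ is the vacuum.

Consider two such problems, $j=1,2$, and let a nonempty connected open set $\Gamma$ be identified with a part of both boundaries. We say that the problems \emph{have the same data on $\Gamma$} if one of the following holds:
\begin{itemize}
\item[(a)] $\mathcal C_1=\mathcal C_2$ on densities supported in $\R\times\Gamma$;
\item[(b)] for some open interval $I$ and some $\beta_1,\beta_2$, we have $\mathcal W_{1,\beta_1}=\mathcal W_{2,\beta_2}$ on densities supported in $I\times\Gamma$.
\end{itemize}
Both $I$ and $\Gamma$ may be arbitrarily small.

\begin{theorem}\label{one}
Let $g_1,g_2$ be stationary asymptotically AdS metrics carrying Klein--Gordon fields that satisfy \eqref{pos} and have the same data on $\Gamma$. Then the fields have the same $m^2$, and there is a diffeomorphism $\psi:\R\times X_1\to\R\times X_2$ of the form \eqref{map}, equal to the identity on $\R\times\Gamma$, such that
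\[
\psi^*g_2=\kappa^{\frac4{n-1}}g_1 .
\]
Here $\kappa\in C^\infty(X_1)$ is positive and
\begin{equation}\label{kappa}
\Box_{g_1}\kappa=m^2\big(\kappa-\kappa^{\frac{n+3}{n-1}}\big),\qquad \kappa|_{Y_1}=1 .
\end{equation}
If $X_1$ is compact and $m^2\le0$, then $\psi^*g_2=g_1$.
\end{theorem}

A factor $\kappa$ satisfying \eqref{kappa} changes neither $G$ nor $q$, so one field cannot detect it. A second field removes it.

\begin{theorem}\label{two}
If the hypotheses of Theorem \ref{one} hold for two fields with different values of $m^2$, then $\psi^*g_2=g_1$.
\end{theorem}

{\bf Remark 2.1.} The topology of $X$ is recovered, and $\theta$ is recovered up to an exact form. Hence all circulations of $\theta$ are determined. This is the gravitational counterpart of the effect studied in [E2].

{\bf Remark 2.2.} A change of the conformal frame on the boundary multiplies $\gamma v$ by a positive function on $Y$. The proof uses only the supports of boundary values, so the theorems remain true if the data agree only up to such a factor.

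{\bf Remark 2.3.} We do not treat time-dependent metrics or ergoregions, and we say nothing about the region behind a horizon. For non-uniqueness caused by hidden regions see [OS].

Both theorems follow from a result on the general equation \eqref{P}.

\begin{theorem}\label{main}
Let $(X_j,G_j,q_j)$, $j=1,2$, satisfy \eqref{G}, \eqref{sing}, \eqref{pos} and have the same data on $\Gamma$. Then there is a diffeomorphism $\psi:\R\times X_1\to\R\times X_2$ of the form \eqref{map}, equal to the identity on $\R\times\Gamma$, such that $\psi^*G_2=G_1$ and $\varphi^*q_2=q_1$.
\end{theorem}

Dirichlet obstacles are included here, since they are components of $Y$ with $\nu=1/2$.

\medskip
{\bf Proof of Theorem \ref{one}.}
Identify the two spacetimes by the map $\psi$ of Theorem \ref{main}. Then $q_1=q_2$, so $\nu_1=\nu_2$ by \eqref{sing}. The function $\kappa=w_2/w_1$ is smooth on $X_1$ and equals $1$ on $Y_1$. We have
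\[
w_2^{-1}\Delta_hw_2-w_1^{-1}\Delta_hw_1=\kappa^{-1}w_1^{-2}\operatorname{div}(w_1^2\nabla\kappa)=\kappa^{-1}\Omega_1^2\,\Box_{g_1}\kappa .
\]
Together with \eqref{q} this gives \eqref{kappa}.

On functions of $p$ alone, $\Box_{g_1}$ is an elliptic operator without a zeroth order term. Let $X_1$ be compact. If $m^2<0$, the sign of the right side of \eqref{kappa} excludes a maximum with $\kappa>1$ and a minimum with $\kappa<1$. If $m=0$, the strong maximum principle applies. In both cases $\kappa=1$. \qed

\medskip
{\bf Proof of Theorem \ref{two}.}
The two fields give two isometries $\varphi:(X_1,h_1)\to(X_2,h_2)$ that agree on $\Gamma$. They therefore coincide and give the same $\kappa$. Subtracting the two equations \eqref{kappa} we get $\kappa=1$. \qed

\section{The proof of the main theorem.}

We shall use the following theorem of Tataru [T] (see also [RZ], [H], and [E3], Theorem 1.1). Its hypotheses are that the coefficients are smooth and independent of $t$, and that the principal symbol is elliptic on covectors annihilating $\p_t$. Both hold for $P$.

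\medskip
(T) \emph{A smooth solution of $Pv=0$ in an open subset of $\R\times X^\circ$ that vanishes on one side of a noncharacteristic hypersurface vanishes near that hypersurface.}
\medskip

A solution that is smooth in $t$ with values in distributions is smooth in $\R\times X^\circ$, by the ellipticity of $\Delta_h$. This applies to elements of $\HH^\infty$ and to solutions mollified in $t$.

We may replace $t$ by $t+a$, and $\theta$ by $\theta-da$, whenever $a\in C_0^\infty(X)$ vanishes on $Y$ and $|\theta-da|_h<1$. The region between the two initial slices meets $\R\times Y$ only along their common boundary. Hence the test states are the same for both slices, and their energies agree by the divergence theorem. So $\HH$ does not change.

\medskip
{\bf Goursat coordinates} (c.f. [E2], \S3).
Let $\Gamma$ be either an open part of $Y$ or a piece of a hypersurface in $X^\circ$, and fix $y_0\in\Gamma$. In the first case the \emph{outer side} of $\Gamma$ is $X^\circ$. In the second case we choose one side as outer and call the other one inner. Let $t_\Gamma=t+a_0(y)$ be a function on $\R\times\Gamma$ whose differential is timelike for the induced metric. If $\Gamma\subset Y$ we take $t_\Gamma=t$.

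Near $\R\times\{y_0\}$ the eikonal equation has two solutions $s_\pm=t+a_\pm(p)$ equal to $t_\Gamma$ on $\R\times\Gamma$. We label them so that $s_+>s_-$ on the outer side, and define $x$ and a new time $t$ by $s_\pm=t\pm x$. We extend coordinates $y$ from $\Gamma$ by $G^{-1}(ds_+,dy)=0$. They do not depend on time. The principal symbol of $P$ is then a positive multiple of
\begin{equation}\label{symb}
-\xi_t^2+\xi_x^2+2(b\cdot\eta)(\xi_x-\xi_t)+A_0(\eta,\eta),\qquad A_0>0 .
\end{equation}
In particular $dt$ is timelike, and $|dx|\le|dt|$ along causal curves.

The new time can be taken as the global time function. To see this, subtract a constant so that the difference $a$ of the two times vanishes at $y_0$. Multiply $a$ by a cutoff $\chi$ that equals $1$ near $y_0$ and has $\operatorname{dist}(p,y_0)|d\chi|$ small. Then $|\theta-d(\chi a)|_h<1$ by convexity of the norm.

Write $v=\omega z$, where $\omega^2G^{xx}|\det G|^{1/2}=1$. Then \eqref{P} becomes formally self-adjoint with respect to $dt\,dx\,dy$ and takes the form
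\begin{equation}\label{gour}
z_{tt}+2Zz_t=Hz,\qquad H=\p_x^2+2Z\p_x-A .
\end{equation}
Here $Z$ and $A$ are differential operators in $y$ of orders one and two, with coefficients smooth for $x>0$. A state with data $z=0$, $z_t=f$ has energy $\int|f|^2dx\,dy$.

\begin{lemma}\label{sweep}
There is $C_1$ with the following property for small $r$ and for $y_1$ near $y_0$. If a smooth solution vanishes near the set $\{x=0,\ |t|<r,\ |y-y_1|<C_1r\}$, then it vanishes for $x>0$, $x+|t|<r$, $|y-y_1|<r$.
\end{lemma}

{\bf Proof.}
Let $C=2\sup|b|$ and $C_1=C+2$. Take a smooth nondecreasing function $k$ with $k(s)=0$ for $s\le(C+1)r$ and $k(s)\ge r$ for $s\ge C_1r$. For $0\le x\le r$ put
\[
\Psi=x+\sqrt{t^2+\e^2}+k\big(|y-y_1|+Cx\big).
\]
The covector $d\Psi$ has $\xi_x=1+Ck'$, $|\xi_t|<1$ and $|\eta|\le k'$. On it \eqref{symb} is at least $(\xi_x-\xi_t)(\xi_x+\xi_t-Ck')>0$.

Suppose that the support of the solution meets $\{\Psi<r\}$. Then $\Psi$ attains its minimum over the support at a point of this set, and $x>0$ there by the hypothesis. This contradicts (T). It remains to let $\e\to0$. \qed

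\medskip
It follows that \emph{a solution on a connected manifold that vanishes on $\R\times O$, where $O$ is open and nonempty, vanishes identically.} Indeed, mollify in $t$ and touch the spatial projection of the support by a small ball. Then (T), followed by Lemma \ref{sweep} at every time, gives a contradiction.

The next two lemmas deal with the singular boundary. Expansions of the first kind are well known (c.f. [V]).

\begin{lemma}\label{asym}
Let $v\in\HH^\infty$. Locally near $\R\times Y$ we have $v=\rho^{\frac12+\nu}\gamma v+O(\rho^{1+\nu})$, where $\gamma v$ is smooth and is bounded by finitely many norms $\|L^kv\|$. If $\gamma v=0$ on an open set, then $v$ and its derivatives vanish there to infinite order in $\rho$.
\end{lemma}

{\bf Proof.}
Use boundary normal coordinates $(\rho,y)$ of $h$. By \eqref{pos}, all $\p_t^kv$ are locally in $H^1$ and vanish on $Y$. By \eqref{sing} and Hardy's inequality, $Q$ is bounded and coercive on $H_0^1$ of a small half-ball. The $y$-derivatives of $q$ are $O(\rho^{-1})$. Hence the usual induction with difference quotients in $y$, applied to $(-\Delta_h+q)v=-\alpha v_{tt}-Bv_t$, shows that all derivatives of $v$ in $(t,y)$ are locally in $H^1$ and vanish on $Y$. In particular they are $O(\rho^{1/2})$.

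Add $\int_0^\rho\theta(\p_\rho)d\rho$ to $t$. In the new coordinates
\begin{equation}\label{norm}
G=d\rho^2+G',
\end{equation}
where $G'$ contains only $dt$ and $dy$. After multiplying $v$ by $(\det h)^{1/4}$, the equation becomes
\[
\big(-\p_\rho^2+(\nu^2-\tfrac14)\rho^{-2}\big)v=\rho^{-1}Rv ,
\]
where $R$ is a differential operator in $(t,y)$ with smooth coefficients.

Suppose that all derivatives of $v$ in $(t,y)$ are $O(\rho^k)$ for some $k\ge1/2$. Integrating this Euler equation we get
\[
v=c\,\rho^{\frac12+\nu}+O(\rho^{k+\frac12}),
\]
and the same for these derivatives. The solution $\rho^{\frac12-\nu}$ is excluded by $v=O(\rho^{1/2})$. Finitely many steps give the first assertion, with estimates. Where $c=0$ the iteration continues indefinitely. The derivatives in $\rho$ are then estimated from the equation. \qed

\begin{lemma}\label{carl}
If $v\in\HH^\infty$ and $\gamma v=0$ near a point of $\R\times Y$, then $v=0$ in a neighborhood of this point in $\R\times X$.
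\end{lemma}

{\bf Proof.}
Use the coordinates \eqref{norm}, centered at the point. We may assume that $v$ is real and vanishes to infinite order at $\rho=0$ for $|t|,|y|\le2\delta$, where $\delta<1/4$. For large $M,N,\tau$ put
\[
\ell=-\rho+\tfrac M2\rho^2-\tfrac12|y|^2,\qquad
\Phi=\tau\big(\ell-\tfrac12t^2\big)-N\log\rho,\qquad
\mu=\tau+N/\rho .
\]
We work in the region $|t|<1$, $|y|<\delta$, $0<\rho<1/(2M)$. The constants $C$ below do not depend on $M,N,\tau$, and $|\p W|$ denotes the Euclidean length of the full gradient. In this region
\[
\mu/2\le-\Phi_\rho\le\mu,\qquad |\p\Phi|\le C\mu,\qquad
\nabla^2\Phi=\Phi_{\rho\rho}\,d\rho^2+O(\mu),
\]
and $\Phi_{\rho\rho}=M\tau+N\rho^{-2}\ge M\mu$.

Let $W$ be real and smooth, vanish to infinite order at $\rho=0$, and vanish near the rest of the boundary of the region. Write $e^\Phi Pe^{-\Phi}=S_1+S_2$, where
\[
S_1=-\Box_G-G(\nabla\Phi,\nabla\Phi)+q,\qquad S_2=2\nabla\Phi+\Box_G\Phi .
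\]
Integration by parts gives
\[
2(S_1W,S_2W)=\int4\nabla^2\Phi(\nabla W,\nabla W)+\Big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Box_G^2\Phi-2G(\nabla\Phi,\nabla q)\Big)W^2 .
\]
We have $|\Box_G^2\Phi|\le C(N\rho^{-4}+M\tau)$ and $|G(\nabla\Phi,\nabla q)|\le C\mu\rho^{-3}$. On the other hand, $\Phi_{\rho\rho}\mu^2$ is at least each of $N^3\rho^{-4}$, $M\tau^3$ and $N^2\mu\rho^{-3}$. So for large $N$ and $\tau$
\begin{equation}\label{c1}
2(S_1W,S_2W)\ge\int\big(\tfrac M2-C\big)\mu^3W^2-C\mu|\p W|^2 .
\end{equation}

Since $\p_t$ is timelike, $|\p W|^2\le CG(\nabla W,\nabla W)+CW_t^2$. Also $|\mu q|+|\Box_G\mu|\le C\mu^3$. Integrating by parts in $(S_1W,\mu W)$ we therefore obtain
\begin{equation}\label{c2}
\int\mu|\p W|^2\le C\|S_1W\|\,\|\mu W\|+C\int\big(\mu^3W^2+\mu W_t^2\big).
\end{equation}
We have $\|(S_1+S_2)W\|^2\ge\|S_1W\|^2+2(S_1W,S_2W)$. So \eqref{c1} and \eqref{c2} give, for large $M$,
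\begin{equation}\label{c3}
M\int\mu^3W^2\le C\|e^\Phi Pe^{-\Phi}W\|^2+C\int\mu W_t^2 .
\end{equation}
We now fix $N$, and fix $M$ much larger than this $C$. Only $\tau$ will tend to infinity, and $c$ will denote various positive constants.

Put $u=\chi(t)\chi_1(\rho,y)v$. Here $\chi\in C_0^\infty(-\delta,\delta)$ equals $1$ for $|t|\le\delta/2$, and $\chi_1$ equals $1$ near the origin and is supported in $\{\rho<1/(2M),\,|y|<\delta\}$. Then $\ell\le0$ on the support of $u$. On the support of $Pu$ either $|t|\ge\delta/2$ or $\ell\le-c$. Let $u_\tau$ be the convolution in $t$ of $u$ with $(\tau/2\pi)^{1/2}e^{-\tau t^2/2}$. Take $\chi_0\in C_0^\infty(-1,1)$ equal to $1$ for $|t|\le1/2$, and set
\[
W=\chi_0e^\Phi u_\tau .
\]
Every fixed negative power of $\rho$ is harmless, because $u$ vanishes to infinite order. Using $Pu_\tau=(Pu)_\tau$ and $t^2+(t-t')^2\ge t'^2/2$, we get
\[
\|e^\Phi Pe^{-\Phi}W\|=O(e^{-c\tau}).
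\]

For fixed $(\rho,y)$ the function $F=e^{-\tau t^2/2}u_\tau$ is entire in $t$, and $\|F(\cdot\pm i/2)\|_{L^2(\R)}\le e^{\tau/4}\|u\|_{L^2(\R)}$. Split its Fourier transform at the frequency $\tau$. This gives, for large $\tau$,
\[
\|F_t\|_{L^2(\R)}\le\tau\|F\|_{L^2(\R)}+e^{-\tau/8}\|u\|_{L^2(\R)} .
\]
The part of $F$ in $|t|\ge1/2$ is exponentially small. Hence
\[
\int\mu W_t^2\le2\int\mu^3W^2+O(e^{-c\tau}).
\]
Now \eqref{c3} yields $\|W\|+\|W_t\|=O(e^{-c\tau})$. Therefore the trace $W|_{t=0}=e^{\tau\ell}\rho^{-N}u_\tau|_{t=0}$ is $O(e^{-c\tau})$ in $L^2$. Since $u_\tau\to u$, we conclude that $u=0$ where $t=0$ and $\ell>-c$. The same argument, with the same $c$, applies to the translates of $v$ by times less than $\delta$. \qed

\medskip
We turn to the two Green's formulas. The first is conservation of energy, which is built into $\HH$. For the second, put
\[
\sigma(v,v')=\int_{t=0}\Big(\alpha(v_t\bar v'-v\bar v'_t)+Bv\,\bar v'\Big)dV_h .
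\]
This form is skew-Hermitian and is defined whenever one argument is a test state. If $\sigma(v,v')=0$ for all test states $v'$ with data in an open set, then the data of $v$ vanish in that set. Equation \eqref{P} gives
\begin{equation}\label{se}
\sigma(u_t,v)=-\langle u,v\rangle\qquad\text{for }u\in D(L)\text{ and test states }v .
\end{equation}
In particular $L$ is injective.

\begin{lemma}\label{U}
If the two problems have the same data on $\Gamma$, then there is a unitary operator $U:\HH_1\to\HH_2$ that commutes with time translations and with complex conjugation, and such that
\begin{equation}\label{gam}
\gamma_2Uv=\gamma_1v\quad\text{on }\R\times\Gamma,\qquad v\in\HH_1^\infty .
\end{equation}
For all test states $v\in\HH_1$ and $v'\in\HH_2$ it satisfies
\begin{equation}\label{green}
\sigma_2(Uv,v')=\sigma_1(v,U^{-1}v').
\end{equation}
\end{lemma}

{\bf Proof.}
Let $f,f'$ be real and supported in $I\times\Gamma$, where $I=\R$ in case (a). Let $E_j$ be the spectral measure of $L_j$ paired with $J_jf$ and $J_jf'$. In case (a), translating $f$ in time gives $\lambda E_1=\lambda E_2$.

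In case (b), the functions $\int e^{-it\lambda}b_{\beta_j}(\lambda)dE_j(\lambda)$ agree for small $t$. They are continuous boundary values of functions holomorphic in the strip $-\min(\beta_1,\beta_2)<\operatorname{Im}t<0$. Hence they agree for all $t$, and $b_{\beta_1}E_1=b_{\beta_2}E_2$. Conjugation anticommutes with $L_j$, so the reflection $\lambda\to-\lambda$ takes $E_j$ to $\overline{E_j}$. Since $b_\beta(\lambda)-b_\beta(-\lambda)=\lambda$, we again get $\lambda E_1=\lambda E_2$.

The operators $L_j$ are injective, so $E_1=E_2$. Therefore the rule
\[
U\,e^{-itL_1}J_1f=e^{-itL_2}J_2f
\]
defines an isometry between the linear spans of these vectors.

These spans are dense. Suppose that $v$ is orthogonal to one of them, and let $\zeta\in C_0^\infty(\R)$. Then $\gamma\zeta(L)v=0$ on $\R\times\Gamma$. By Lemmas \ref{carl} and \ref{sweep}, $\zeta(L)v$ vanishes on some cylinder $\R\times O$, and hence everywhere. So $v=0$. Thus $U$ is unitary, and \eqref{gam} follows from the definition of $J_j$.

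It remains to prove \eqref{green}. For a test state $v$, the functional $u\mapsto\sigma(u,v)$ is bounded on $\HH$ by \eqref{pos}. Write it as $\langle u,v^\flat\rangle$. By \eqref{se}, $\langle u_t,v^\flat\rangle=-\langle u,v\rangle$ for all $u\in D(L)$. Hence $v^\flat\in D(L)$ and $\p_tv^\flat=v$. Using \eqref{se} once more,
\[
\sigma_2(Uv,v')=-\langle Uv^\flat,v'\rangle=-\langle v^\flat,U^{-1}v'\rangle=\sigma_1(v,U^{-1}v').\qed
\]

We call a local diffeomorphism $\psi$ of the form \eqref{map}, defined on $\R\times O$ with $O\subset X_1^\circ$ open, a \emph{matching} if
\[
\psi^*G_2=G_1,\qquad\varphi^*q_2=q_1,\qquad (Uv)\circ\psi=v\quad\text{for all }v\in\HH_1 .
\]
The first condition means that $\varphi^*h_2=h_1$ and $da=\theta_1-\varphi^*\theta_2$. The following theorem is the local step of the proof.

\begin{theorem}\label{loc}
{\rm(I)} Let $y_0$ be a point of the observed set $\Gamma$. After replacing $U$ by $-U$ if necessary, the map that identifies the Goursat coordinates of the two problems is a matching near $y_0$.

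{\rm(II)} Let a matching be given on the inner side of a hypersurface in $X_1^\circ$. Suppose that it extends to the hypersurface as a smooth local diffeomorphism with values in $\R\times X_2^\circ$. Then it extends as a matching to a neighborhood of each point $y_0$ of the hypersurface.
\end{theorem}

{\bf Proof.}
In case (II) we denote the hypersurface by $\Gamma$ too, and transport $t_\Gamma$ and $y$ to the second spacetime by $\psi$. The Goursat coordinates then correspond under $\psi$ for $x<0$. In both cases, for $v\in\HH_1^\infty$,
\begin{equation}\label{supp}
v\text{ vanishes near a point of }\R\times\Gamma\quad\Longleftrightarrow\quad Uv\text{ vanishes near that point}.
\end{equation}
In case (I) this follows from \eqref{gam} and Lemma \ref{carl}. In case (II) it follows from (T).

We work in a small box $\BB=\{0<x<r,\ |y-y_0|<r\}$. The support of a state will mean the support of its Cauchy data at $t=0$. We first establish two properties of supports.

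\smallskip
(A) \emph{There is $C_2$ such that, if a test state $v$ is supported in $\BB\cap\{x<\e,\ y\in K\}$, then $Uv$ is supported within distance $C_2\e$ of $\{x=0,\ y\in K\}$.}
\smallskip

Let $v'\in\HH_2$ be a test state supported farther away than this. If $C_2$ is large, finite speed shows that $v'$ vanishes near $\{x=0,\ |t|<\e,\ \operatorname{dist}(y,K)<C_1\e\}$. By \eqref{supp} so does $U^{-1}v'$. By Lemma \ref{sweep} the data of $U^{-1}v'$ vanish on the support of $v$. Now \eqref{green} gives $\sigma_2(Uv,v')=0$, which proves (A).

\smallskip
(B) \emph{If a test state $v$ is supported in $\BB$ on one side of a level $x=r_0$, then the data of $Uv$ vanish in $\BB$ on the other side.}
\smallskip

Suppose first that $v$ is supported in $x>r_0$. Since $|dx|\le|dt|$ on causal curves, $v$ vanishes near $\{x=0,\ |t|<r_0\}$. By \eqref{supp} and Lemma \ref{sweep}, the data of $Uv$ vanish in $\BB\cap\{x<r_0\}$. The same holds for $U^{-1}$. If $v$ is supported in $x<r_0$, apply this to $U^{-1}v'$ with $v'$ supported in $\BB\cap\{x>r_0\}$, and use \eqref{green}. This proves (B).

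\smallskip
Now use the unknown $z$ of \eqref{gour}. For a test state with data $(f_0,f_1)$ in $\BB$, write the data of its image under $U$, restricted to $\BB$, as
\[
(T_{00}f_0+T_{01}f_1,\ \ T_{10}f_0+T_{11}f_1).
\]
The operators $T_{jk}$ map $C_0^\infty(\BB)$ to $C^\infty(\BB)$. Since $U$ is unitary, $V=T_{11}$ is bounded on $L^2(\BB)$. By \eqref{pos}, $T_{01}$ is bounded from $L^2(\BB)$ to $H^1_{loc}(\BB)$. By (B), both operators commute with the indicator functions of intervals in $x$, and hence with continuous functions of $x$. In particular $e^{i\lambda x}T_{01}f=T_{01}(e^{i\lambda x}f)$ stays bounded in $H^1_{loc}$ as $\lambda\to\infty$. Therefore $T_{01}=0$.

The operator $U$ commutes with $\p_t$, which acts on data by $(f_0,f_1)\mapsto(f_1,H_jf_0-2Z_jf_1)$. Applying this to the data $(0,f)$ and $(f,0)$ we get
\begin{equation}\label{int}
T_{00}=V,\qquad T_{10}=0,\qquad VZ_1=Z_2V,\qquad VH_1=H_2V .
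\end{equation}
Commute the last identity with $x$. Since $[H_j,x]=2\p_x+2Z_j$, we obtain
\[
V(\p_x+Z_1)=(\p_x+Z_2)V,\qquad\text{and so}\qquad V\p_x=\p_xV .
\]
This is where the Goursat coordinates are essential: the same operator $Z$ multiplies $\p_t$ and $\p_x$ in \eqref{gour}.

Let $\chi\in C_0^\infty(0,r)$ equal $1$ on an interval, and let $f=f(y)$ be a test function. Then $\p_xV(\chi f)=V(\chi'f)$ vanishes on this interval, so $V(\chi f)$ does not depend on $x$ there. Since $V$ commutes with functions of $x$, it follows that
\[
V(\chi f)=\chi\,V_0f\qquad\text{for all }\chi\in C_0^\infty(0,r),
\]
where $V_0$ is a bounded operator on $L^2$ in the variable $y$ alone. Take $\chi$ supported in $(0,\e)$ and let $\e\to0$. By (A), $V_0$ does not increase supports. Hence $V_0$ is multiplication by a function $c(y)$, which is smooth and real.

Let $v$ be a test state supported in a much smaller box $\BB_0$ of the same form. By (A), $Uv$ has no data on the outer side outside $\BB$, and none far from $y_0$. In case (II) it has no data on the inner side either, because $(Uv)\circ\psi=v$ there. So the data of $Uv$ are exactly $c$ times those of $v$. Comparing the energies of the states $(0,f)$ gives $|c|=1$. Thus $c$ is constant on $\BB_0$ and equals $\pm1$.

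Now \eqref{int} gives $Z_1=Z_2$ and $H_1=H_2$ in $\BB_0$. Hence $G_1$ and $G_2$ are conformal there in the Goursat coordinates. They are equal, because $G_j(\p_t,\p_t)=-1$. It follows that $\omega_1=\omega_2$ and $q_1=q_2$.

If $v'$ is a test state supported in $\BB_0$, then so is $U^{-1}v'=cv'$. For such $v'$, formula \eqref{green} extends by continuity to all $v\in\HH_1$. It shows that $Uv=cv$ in $\BB_0$ at $t=0$, and by translation at all times. This proves (I).

In case (II), some smooth solution does not vanish at $(0,y_0)$, so $c=1$ by continuity. The map $\varphi$ is an isometry on each side of $\Gamma$. It is therefore the identity in geodesic normal coordinates based on $\Gamma$, and is smooth. The function $a$ is continuous and $da=\theta_1-\varphi^*\theta_2$ on each side, so $a$ is smooth too. \qed

\medskip
We pass to the global step. The maps given by Theorem \ref{loc}(I) at different points of $\Gamma$ agree on their overlaps, and so do the signs. Since $\Gamma$ is connected, we may assume that they are all matchings.

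Let $\hat X$ be the connected component, containing their germs, of the space of germs of matchings at points of $X_1^\circ$. An isometry of a connected manifold is determined by one germ, so $\hat X$ is a Hausdorff manifold. It carries a function $a$ and two local isometries $\pi_j:\hat X\to X_j^\circ$, which send a germ to its base point and to the image of that point under $\varphi$.

\begin{lemma}\label{cover}
The maps $\pi_1$ and $\pi_2$ are coverings.
\end{lemma}

{\bf Proof.}
Let $\hat p\in\hat X$. Suppose that the exponential maps at $\pi_1\hat p$ and $\pi_2\hat p$ are diffeomorphisms of balls of radius $r_0$ into $X_1^\circ$ and $X_2^\circ$. We claim that $\hat p$ extends to a matching on the ball of radius $r_0$.

Assume that it extends to radius $r<r_0$. On this ball $\varphi$ is linear in normal coordinates, and $a$ is obtained by integrating $\theta_1-\varphi^*\theta_2$ along the radii. Hence $\psi$ is a smooth diffeomorphism up to the bounding sphere. Theorem \ref{loc}(II) extends it across every point of the sphere. The extensions are given by the same formulas, so they fit together on a larger ball. This proves the claim.

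Now take a smooth path $p(s)$, $0\le s\le1$, in $X_1^\circ$, and suppose that it has been lifted for $s<1$. The image of the lift under $\pi_2$ has finite length. By completeness it converges to a point $p_2\in X_2$. The function $a$ converges along the lift, because $|da|\le2$.

Choose a test state $v$ with $v(0,p(1))\ne0$. Since $(Uv)\circ\psi=v$, the solution $Uv$ has a nonzero limit along the image of the path $(0,p(s))$. By Lemma \ref{asym}, $Uv$ tends to zero at $\R\times Y_2$. Hence $p_2\in X_2^\circ$, and the claim extends the lift to $s=1$.

So the local isometry $\pi_1$ has the path lifting property and is a covering. The inverse of a matching is a matching for $U^{-1}$, so the same holds for $\pi_2$. \qed

\medskip
It remains to show that the coverings have one sheet. This does not follow from the definition of a matching alone, because solutions need not separate the points of spacetime. In exact AdS space, for instance, all solutions are periodic in time for suitable masses. We therefore use causality.

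Let $O$ be a box $\BB_0$ from case (I) of Theorem \ref{loc}. Use the Goursat times there, and identify $\R\times O$ with its image. For $F\in C_0^\infty(\R\times X_j^\circ)$, let $S_jF$ be the solution of $P_ju=F$ that vanishes for large $t$. By Duhamel's formula its data at time $t$ are
\[
-\int_t^\infty e^{-i(t-s)L_j}\big(0,\alpha^{-1}F(s)\big)\,ds .
\]
The operator $U$ fixes the test states supported in $O$ and preserves the data of every state in $O$. Hence $S_1F=S_2F$ in $\R\times O$ whenever $F$ is supported in $\R\times O$.

Fix $p\in O$ and $\chi\in C_0^\infty(\R)$. Define distributions $u_j$ on $\R\times X_j^\circ$ by
\[
\langle u_j,F\rangle=\int\chi(t)\,(S_jF)(t,p)\,dt .
\]
Then $P_ju_j=\chi(t)\delta_p$, and $u_1=u_2$ in $\R\times O$. Lift them to $\R\times\hat X$ by
\[
\hat u_1=u_1(t,\pi_1\hat p),\qquad\hat u_2=u_2\big(t+a(\hat p),\pi_2\hat p\big).
\]
Both operators $P_j$ lift to the same operator $\hat P$.

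The set $D=\pi_1^{-1}(p)\cup\pi_2^{-1}(p)$ is closed and discrete. Its complement is connected, since $n\ge2$. The difference $\hat u_1-\hat u_2$ solves $\hat Pu=0$ outside $\R\times D$ and vanishes on an open cylinder. By the consequence of Lemma \ref{sweep}, it is supported in $\R\times D$.

The operator $\hat P$ raises by two the transversal order of any nonzero distribution supported on a line $\R\times\{\hat p\}$. But $\hat P(\hat u_1-\hat u_2)$ is a measure. Hence $\hat u_1=\hat u_2$, and so the sources agree:
\[
\sum_{\pi_1\hat p=p}\chi(t)\,\delta_{\hat p}=\sum_{\pi_2\hat p=p}\chi\big(t+a(\hat p)\big)\,\delta_{\hat p}.
\]
Since $\chi$ is arbitrary, $\pi_1^{-1}(p)=\pi_2^{-1}(p)$ and $a=0$ on this set. Since $p\in O$ is arbitrary, every germ in $\hat X$ lying over $O$ is the original one. Thus both coverings have one sheet.

We have obtained an isometry $\varphi=\pi_2\circ\pi_1^{-1}$ of $X_1^\circ$ onto $X_2^\circ$ and a function $a$ such that $\psi^*G_2=G_1$ and $\varphi^*q_2=q_1$. The isometry extends to the metric completions $X_1$ and $X_2$. It preserves $\rho$ and the normal geodesics, so it is smooth up to the boundary. Then $a$ is smooth up to the boundary as well, because $da=\theta_1-\varphi^*\theta_2$. Near $\Gamma$ the map $\psi$ identifies the Goursat coordinates, so it is the identity on $\R\times\Gamma$. Theorem \ref{main} is proved. \qed

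\end{document}
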